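\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
\title{On the sum of two primes and three powers of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that every sufficiently large even integer is the sum of two primes and three powers of two. This improves a result of H.~Li and Z.~Liu, who needed six powers, or five under the Generalized Riemann Hypothesis.
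\end{abstract}
\maketitle

\section{Introduction}

This paper is about the equation
\begin{equation}\label{GL}
N=p_1+p_2+2^{j_1}+\dots+2^{j_K},
\end{equation}
where $p_1,p_2$ are primes and $j_1,\dots,j_K$ are positive integers. The Goldbach--Linnik problem asks for a small $K$ such that \eqref{GL} is soluble for all large even $N$.

Linnik \cite{Lin} showed that some $K$ is admissible, and Gallagher \cite{Gal} simplified the proof. The first unconditional value, $K=54000$, is due to J.~Liu, M.-C.~Liu and Wang \cite{LLW}. Heath-Brown and Puchta \cite{HP} reached $K=13$ and Pintz and Ruzsa \cite{PR} reached $K=8$. Both pairs of authors obtained $K=7$ under the Generalized Riemann Hypothesis (GRH).

Recently Johnston and Trudgian \cite{JT} obtained $K=6$ under GRH and $K=4$ under the Elliott--Halberstam conjecture. They also deduced $K=7$ from an estimate of Maynard, Pandey and Radziwi\l\l. The best result so far is that of H.~Li and Z.~Liu \cite{LL}: $K=6$ unconditionally and $K=5$ under GRH. They also announce an unconditional proof for $K=5$. We prove that $K=3$ is admissible.

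\begin{thm}
Every sufficiently large even integer $N$ can be written as
\[
N=p_1+p_2+2^{j_1}+2^{j_2}+2^{j_3}
\]
with primes $p_1,p_2$ and positive integers $j_1,j_2,j_3$. The number of such representations is $\gg N\log N$.
\end{thm}

The threshold for $N$ is ineffective, since Siegel's theorem is used.

The works just quoted discard the set where the exponential sum over powers of two is large by means of a pointwise bound for the sum over primes. On the remaining set they apply an upper bound sieve for prime pairs. We change both steps.

The first gain comes from estimating the sum over primes in mean square. We can discard a set of measure $N^{-1/3-\epsilon}$, whereas the pointwise bound requires $N^{-1/2-\epsilon}$ even under GRH. The main tool is the bilinear estimate of Lemma~\ref{typeII}. Its opening reduction to a lattice point problem resembles that of Maynard \cite{May}.

The second gain, in \S\ref{middle}, is a bound for the $L^2$-mass of the primes on the set where the sum over powers of two has intermediate size. We test the primes against truncated divisor sums, as in Goldston's form \cite{Gol} of the Bombieri--Davenport method, but we multiply these sums by averages of shifts of the primes themselves. The resulting correlations are treated by a Cauchy--Schwarz argument of the kind used by Green and Tao \cite{GT}. The numerical constant in the prime pair sieve then plays no role.

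A smaller gain comes from weighting residue classes, an idea used for Romanov's problem by Elsholtz and Schlage-Puchta \cite{ES}.

Applying the Theorem after subtracting $K-3$ powers of two, each at most $N/(2K)$, we get the following statement.

\begin{cor}
For each fixed $K\ge3$ and all large even $N$, equation \eqref{GL} has $\gg_K N(\log N)^{K-2}$ solutions.
\end{cor}

\section{Definitions}

Throughout, $N\to\infty$ through even integers, $\epsilon>0$ is small and fixed, and $C$ denotes constants which may change from line to line. We write $e(x)=e^{2\pi ix}$ and $\widehat F(\alpha)=\sum_nF(n)e(n\alpha)$. The functions $\tau(n)$ and $\omega(n)$ count divisors and prime factors, $\|x\|$ is the distance to the nearest integer, and $q\sim Q$ means $Q\le q<2Q$.

Let $P=P(N)$ tend to infinity along the sequence of Lemma~\ref{period}, with $2^P\le\log\log N$. Put
\[
W=2\prod_{p\mid 2^P-1}p,\qquad \varpi=\frac{\varphi(W)}W,\qquad \U=\{n\in\mathbb Z:(n,W)=1\}.
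\]
For $j\ge1$ the class of $2^j$ modulo $W$ depends only on $j$ modulo $P$. Let $L$ be the largest multiple of $2P$ with $2^L\le N/\log^2N$, and let
\[
w(x)=\tfrac59+\tfrac83x(1-x),\qquad\text{so that}\qquad\int_0^1w(x)\,dx=1.
\]
Divide $\{1,\dots,L\}$ into blocks of $P$ consecutive integers. On the $k$-th block let $w_j$ be proportional to $w((k-\frac12)P/L)$, normalized by $\sum_jw_j=L$. Define
\[
G_r(\alpha)=\frac PL\sum_{j\equiv r\ (P)}w_je(2^j\alpha),\qquad
G=\frac1P\sum_{r=1}^PG_r,\qquad T=\frac1P\sum_{r=1}^P|G_r|^2.
\]
Thus $|G|^2\le T\le1$, and $T$ has period $1/W$. Let $g_r$ and $g$ be the probability measures on $\mathbb Z$ with transforms $G_r$ and $G$.

A \emph{shift of order $k$} is a random integer $u$ with $\E\,e(u\alpha)=T(\alpha)^k$. It is symmetric, divisible by $W$, and at most $k2^L$ in size. The operator $\T$ multiplies Fourier transforms by $T$, so that $\T^kF(n)=\E F(n+u)$.

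For $F$ supported on $\U$ we put
\[
\av F=\frac1{\varpi N}\sum_nF(n),\qquad \|F\|_k=\av{|F|^k}^{1/k},\qquad
\sigma_F(I)=\frac1{\varpi N}\int_{T(\alpha)\in I}|\widehat F(\alpha)|^2d\alpha .
\]
So $\sigma_F$ is a measure on $[0,1]$. Let $\one$ be the indicator of $\U\cap[1,N]$. Let $\vartheta(n)=\varpi\log n$ if $n\in(\sqrt N,N]$ is prime and $\vartheta(n)=0$ otherwise, and put $f=\vartheta-\one$. The local densities are the $W$-periodic functions
\[
m_1=\varpi^{-1}1_\U*g,\qquad m_2=m_1*g.
\]
We shall prove that
\begin{equation}\label{goal1}
\sigma_f((\lambda,1])=o(1)\qquad\text{for each fixed }\lambda>\tfrac{10}{27},
\end{equation}
that for each fixed $\delta>0$
\begin{equation}\label{goal2}
\int_{[\delta,1]}r(t)\,d\sigma_f(t)\le\frac12+o(1),\qquad\text{where}\quad
r(t)=\min\Bigl(0.45\,t,\ \frac{1+0.9\,t^2}8\Bigr),
\end{equation}
and that
\begin{equation}\label{goal3}
\frac1W\sum_{n\bmod W}\sqrt{m_1(n)m_2(N-n)}>0.81.
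\end{equation}
These three estimates give the Theorem in \S\ref{final}.

Given a fixed $\lambda\in(0,1)$, we write $E(\lambda)=\{\alpha:T(\alpha)>\lambda\}$ and $Q_0=L^B$, where $B$ is a sufficiently large constant depending on $\lambda$. In bounds of the shape $L^CQ_0^{-c}$, the constant $C$ is independent of $B$. Let $\M$ be the union of the arcs $|\alpha-a/q|\le Q_0^2/N$ with $q\le Q_0^2$. Let $\M^*$ be the set of $\alpha$ such that
\[
\|q\alpha\|\le2N^{-0.19}\quad\text{for some }q=2^id\le N^{0.81}\text{ with }d\le Q_0\text{ odd}.
\]

\section{Lemmas}

We begin with the choice of $P$. For odd $d$, let $\ord(d)$ be the order of $2^P$ modulo $d$. A dash on a sum restricts it to squarefree integers prime to $W$.

\begin{lem}\label{period}
There is a sequence of integers $P$, eventually divisible by any given integer, along which, for every fixed $C\ge1$,
\[
\sideset{}{'}\sum_{d>1}\frac{C^{\omega(d)}}{d\,\ord(d)}=o(1).
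\]
\end{lem}

\begin{proof}
Erd\H os \cite{Erd} proved that $\Pi(n):=\prod_{p\mid2^n-1}(1+1/p)\ll\log\log3n$. Let $P_i=1!\,2!\cdots i!$. Then $\Pi(P_i)$ is nondecreasing and $O(\log i)$, so $\Pi(P_{i+1})/\Pi(P_i)\to1$ along a subsequence. For $P=P_i$ in this subsequence,
\[
\sideset{}{'}\sum_{\ord(d)\le x}\frac{C^{\omega(d)}}d\le\Bigl(\frac{\Pi(P\,x!)}{\Pi(P)}\Bigr)^C.
\]
This is $1+o(1)$ for $x=i+1$, and $O((\log x)^C)$ for integers $x>i$. The lemma follows by partial summation.
\end{proof}

Let $u$ be a shift of fixed order and let $d$ be odd. Fixing all the exponents in $u$ but one, we get
\begin{equation}\label{divprob}
\Prob(d\mid u)\ll1/\ord(d)+P/L.
\end{equation}
For $u\ne0$ put $\s(u)=\prod_{p\mid u,\,p\nmid W}(1+C/p)$. The primes $p>L^2$ contribute a factor $1+O(1/L)$. Expanding the rest of the product and using \eqref{divprob} and Lemma~\ref{period}, we find that
\begin{equation}\label{sing}
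\E\,1_{u\ne0}\bigl(\s(u)^k-1\bigr)=o(1)\qquad\text{for all fixed }C\text{ and }k.
\end{equation}

The next two lemmas concern the powers of two. For equal coefficients, exponential moments were used in \cite{HP,PR}, and the concavity of $\log\cosh\sqrt x$ was used in \cite[\S5]{LL}. We need arbitrary coefficients.

\begin{lem}\label{moment}
For all complex $z_0,\dots,z_n$ we have
\[
\int_0^1\exp\Bigl(\re\sum_jz_je(2^j\theta)\Bigr)d\theta\le\exp\Bigl(\frac5{13}\sum_j|z_j|^2\Bigr).
\]
\end{lem}

\begin{proof}
Put $v=3/10$, $\kappa=15/11$ and $\beta=5/13$, so that $1/v=1/\kappa+1/\beta$. Let
\[
I(m)=\tfrac12(1+m)\log(1+m)+\tfrac12(1-m)\log(1-m)\qquad(|m|\le1).
\]
Then $I(m)/m^2$ is a power series in $m^2$ with positive coefficients, hence convex in $m^2$. Its tangent at $m=0.88$ gives
\[
I(m)\ge0.422\,m^2+0.232\,m^4\ge\frac{m^2}{8v}+\frac{\kappa m^4}{64v^2}.
\]
Let $a\ge0$ and $|y|\le1$. We have
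\[
ma\sqrt{(1+y)/2}\le va^2+\frac{m^2(1+y)}{8v}\le va^2+\frac{y^2}{4\kappa}+I(m).
\]
Since $\log\cosh x=\max_m(mx-I(m))$, it follows that
\[
h(y):=\log\cosh\bigl(a\sqrt{(1+y)/2}\bigr)\le va^2+y^2/(4\kappa).
\]
As $h$ is concave, it lies below some tangent of this parabola. That is, $h(y)\le va^2+by-\kappa b^2$ for some real $b$.

We show by induction on $n$ that the logarithm of the integral is at most $v|z_0|^2+\beta\sum_{j\ge1}|z_j|^2$. For $n=0$ it is at most $|z_0|^2/4$. For $n\ge1$, averaging over $\theta$ and $\theta+1/2$ replaces the factor with $j=0$ by $\exp h(\cos(4\pi\theta+2\arg z_0))$, with $a=|z_0|$. So we may remove this factor at the cost of $\exp(va^2-\kappa b^2)$, if we change $z_1$ by a number of modulus $|b|$. The inequality $v(|b|+|z_1|)^2\le\kappa b^2+\beta|z_1|^2$ completes the induction.
\end{proof}

In particular $\int_0^1|G_r|^{2k}\ll_k(P/L)^k$. Hence a shift $u$ of order $k$ satisfies
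\begin{equation}\label{zero}
\Prob(u=0)=\int_0^1T^k\ll_k(P/L)^k.
\end{equation}

The weight $w$ is chosen so that the next lemma holds with the same exponent for all $h$.

\begin{lem}\label{window}
Fix $\lambda\in(0,1)$ and let $h\in[L/2,L]$ be an integer. Then $E(\lambda)$ is covered by $O(L^2)$ sets $\{\alpha:2^i\alpha\in\Omega\}$, with $0\le i\le L-h$ and $\Omega\subset\mathbb R/\mathbb Z$, such that the $2^{-h}$-neighbourhood $\Omega^+$ of $\Omega$ satisfies
\begin{gather}
\meas\Omega^+\le2^{-0.9\lambda h},\label{meas}\\
\#\{b\bmod d:\xi+b/d\in\Omega^+\}\ll Ld^{1-\lambda/5}\qquad(\xi\in\mathbb R,\ d\le2^h\text{ odd}).\label{grid}
\end{gather}
\end{lem}

\begin{proof}
Take an $\epsilon$-net in the set of $P$-periodic complex sequences of mean square $1$. It has $O_\epsilon(1)^P\ll L$ members. If $T(\alpha)>\lambda$, some member $(a_j)$ satisfies
\[
\re\sum_jw_ja_je(2^j\alpha)\ge(1-\epsilon)\sqrt\lambda\,L.
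\]
Put $w_j^*=w_{j-h}+w_j+w_{j+h}$, where $w_j=0$ outside $[1,L]$. The ratio $w_j/w_j^*$ is nondecreasing for $1\le j\le L-h$. So there is a random $i\in\{0,\dots,L-h\}$ with $\Prob(i<j)=w_j/w_j^*$ for these $j$. It satisfies $w_j=w_j^*\Prob(i<j\le i+h)$ for all $1\le j\le L$. Hence for some $i$ the point $2^i\alpha$ lies in
\[
\Omega=\{\theta:Z(\theta)\ge(1-\epsilon)\sqrt\lambda\,L\},\qquad
Z(\theta)=\re\sum_{j=1}^hz_je(2^j\theta),\quad z_j=w^*_{i+j}a_{i+j}.
\]
Since $z_j\ll\sqrt P$, we have $Z\ge A:=(1-2\epsilon)\sqrt\lambda\,L$ on $\Omega^+$.

Put $y=1-h/L\in[0,1/2]$. Then $V:=\sum|z_j|^2=(J(y)+o(1))L^2/h$, where
\begin{gather*}
J(y)=(1-y)\Bigl(\int_0^1w^2+2\int_0^yw(x)w(y-x)\,dx\Bigr)=\frac{421+yR(y)}{405},\\
R(y)=-171+950y-1040y^2-1120y^3+1152y^4-192y^5.
\end{gather*}
The polynomial $R$ is concave on $[0,1/2]$, and its tangent at $0.35$ gives $R(y)\le4.613-6.438y$. Thus $yR(y)<0.83$ and $J(y)<1.0416$. By Lemma~\ref{moment} and Markov's inequality,
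\[
\meas\Omega^+\le\exp\Bigl(-\frac{13A^2}{20V}\Bigr).
\]
This gives \eqref{meas} for small $\epsilon$, because $0.65/1.0416>0.6240>0.9\log2$.

For \eqref{grid} let $d\ge3$ and $k=\lfloor\log_2d\rfloor$. Split $Z$ into $n=\lceil h/k\rceil$ sums $Z_l$ of at most $k$ consecutive terms. Each $Z_l$ is a function of some $2^m\theta$, with Lipschitz constant $O(\sqrt P\,d)$. As $d$ is odd, the points $2^m(\xi+b/d)$ form a grid of spacing $1/d$. So, with $x=13A/(10V)\ll1$, the mean of $\exp(xZ_l(\xi+b/d))$ over $b$ is at most $e^{O(\sqrt P)}\int_0^1\exp(xZ_l)$. We now bound the mean of $\exp(xZ/n)$ by H\"older's inequality and Lemma~\ref{moment}. The proportion of $b$ with $Z\ge A$ is then at most
\[
e^{O(\sqrt P)}\exp\Bigl(-\frac{13A^2}{20Vn}\Bigr)\ll L\,2^{-0.9\lambda h/n}.
\]
Since $h/n\ge\frac14\log_2d$, this proves \eqref{grid}.
\end{proof}

We turn to sums of Type I.

\begin{lem}\label{typeI}
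Fix $\lambda\in(0,1)$ and $\gamma<(1+0.9\lambda)/2$, and let $D\ll N^\gamma$. Then
\[
\int_{E(\lambda)\setminus\M}\Bigl(\sum_{m\le D}\tau(m)^C\min\Bigl(\frac Nm,\frac1{\|m\alpha\|}\Bigr)\Bigr)^2d\alpha\ll NL^{C}Q_0^{-\lambda/5}.
\]
\end{lem}

\begin{proof}
Write $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le2D$ and $|\beta|\le1/(2qD)$. If $q\nmid m$ then $\|m\alpha\|\ge\frac12\|ma/q\|$, so these terms sum to $O(DN^\epsilon)$. By Lemma~\ref{window} with $h=L$, they contribute $O(N^{1-\epsilon})$ to the integral.

The terms with $q\mid m$ sum to $\ll(L\tau(q))^Cq^{-1}\min(N,1/|\beta|)$. Write $q=2^vd$ with $d$ odd. By \eqref{grid}, for each $\beta$ there are $\ll L^3qd^{-\lambda/5}$ values of $a$ with $\alpha\in E(\lambda)$. Outside $\M$ we have $q>Q_0^2$ or $|\beta|>Q_0^2/N$. So these terms contribute
\[
\ll NL^CQ_0^{-\lambda/5}\sum_{q=2^vd}\tau(q)^Cq^{\lambda/10-1}d^{-\lambda/5},
\]
and the series converges.
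\end{proof}

By a \emph{divisor sum of level $D$} we mean a function $F=1_{J\cap\U}F^*$, where $J\subset[1,N]$ is an interval and
\[
F^*(n)=\sideset{}{'}\sum_{q\le D}\ \sum_{b\bmod q}c(q,b)1_{n\equiv b\ (q)},\qquad\sum_b|c(q,b)|\ll(L\tau(q))^C.
\]
Its \emph{coefficient} $A(a/q)$ is the mean value of the periodic function $F^*(n)e(an/q)$.

\begin{lem}\label{divsum}
Let $\lambda,\gamma$ be as in Lemma~\ref{typeI}, and let $F$ be a divisor sum of level $N^\gamma$. Suppose that $Y\ge1$ and that $|A(a/q)|\le YC^{\omega(q)}/q$ whenever $q>1$ and $(a,q)=1$. Then, uniformly in $F$,
\[
\sigma_F((\lambda,1])\ll|A(0)|^2+o(Y^2).
\]
\end{lem}

\begin{proof}
After splitting into classes modulo $W$, Lemma~\ref{typeI} deals with the complement of $\M$. On the arc of $\M$ with centre $\xi$ we have
\[
\widehat F(\xi+\beta)=A'(\xi)\sum_{n\in J}e(n\beta)+O(N^{\gamma+\epsilon}),
\]
where $A'(\xi)$ is the mean value of $1_\U(n)F^*(n)e(n\xi)$. The error term is negligible. The coefficient $A'(\xi)$ vanishes unless $\xi=a/q+c/W$ with $q$ squarefree and prime to $W$. Moreover $\sum_c|A'(a/q+c/W)|^2=\varpi|A(a/q)|^2$.

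On such an arc $T=T(a/q)+O(PL^{-1}\log L)$. We also have $\sum_{a\bmod q}T(a/q)=q\Prob(q\mid u)$, where $u$ has order $1$. Using $1_{E(\lambda)}\le T/\lambda$ and \eqref{divprob}, we see that $\M$ contributes
\[
\ll|A(0)|^2+Y^2\sideset{}{'}\sum_{1<q\le Q_0^2}\frac{C^{\omega(q)}}q\Bigl(\frac1{\ord(q)}+\frac{P\log L}L\Bigr)+o(1).
\]
The last sum is $o(1)$ by Lemma~\ref{period}.
\end{proof}

The following estimate for sums of Type II is the main lemma.

\begin{lem}\label{typeII}
Fix $\lambda\in(10/27,1)$ and let $M\in[N^{0.19},N^{1/3}]$ be an integer. Let $|a_m|\le1$ be supported on the odd $m\in[M,CM]$, and let $b_k$ be supported on $1\le k\le CN/M$. Then
\[
\int_{E(\lambda)\setminus\M^*}\Bigl|\sum_{m,k}a_mb_ke(mk\alpha)\Bigr|^2d\alpha\ll L^CQ_0^{-\lambda/10}M\sum_k|b_k|^2.
\]
\end{lem}

\begin{proof}
Put $H=M^3$ and $Q=M^2$, and apply Lemma~\ref{window} with $h=\min(L,\lfloor\log_2H\rfloor)$. It suffices to treat one pair $(i,\Omega)$. Note that $2^iH\le N$. For $x$ modulo $H$ let
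\[
I_x=\{\alpha\notin\M^*:2^i\alpha\in\Omega\cap[x/H,(x+1)/H)\},\qquad X=\{x:I_x\ne\emptyset\}.
\]
By \eqref{meas} we have $|X|\ll L^3M^{3-2.7\lambda}$. Since $2.7\lambda>1$, there is a small fixed positive power $Y$ of $N$ such that
\begin{equation}\label{Xsize}
|X|\le QY^{-3},\qquad Y\le M/100.
\end{equation}

\smallskip\noindent\textbf{Reduction to a counting problem.}
By duality, the integral over $\bigcup I_x$ equals $|\sum a_mb_k\int\phi(\alpha)e(mk\alpha)d\alpha|^2$ for some $\phi$ supported there with $\int|\phi|^2=1$. Let $y(x)^2=\int_{I_x}|\phi|^2$. We apply Cauchy's inequality in $k$ and insert a majorant of Fej\'er type. This gives the bound
\[
\ll\sum_k|b_k|^2\cdot\frac NM\sum_{m,m'}\iint_{\|m\alpha-m'\alpha'\|\le M/N}|\phi(\alpha)\phi(\alpha')|\,d\alpha\,d\alpha'.
\]
As $m$ is odd and $m\le H$, the map $\alpha\mapsto m\alpha$ is injective on $I_x$. So for given $\alpha'$ the admissible $\alpha\in I_x$ have measure $O(1/N)$, and symmetrically. By Schur's test, the integral over $I_x\times I_{x'}$ is $O(y(x)y(x')/N)$. On multiplying by $2^i$, we see that it vanishes unless
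\begin{equation}\label{near}
\|(mx-m'x')/H\|\ll1/Q.
\end{equation}

Majorize condition \eqref{near} by a nonnegative trigonometric polynomial of degree at most $Q$ with coefficients $O(1/Q)$. Majorize the ranges of $m,m'$ by nonnegative weights whose transforms are $O(M)$ and supported on $\|t\|\le1/M$. The number of pairs $m,m'$ satisfying \eqref{near} is then
\[
\ll\#\{0\le q\le Q:x,x'\in X_q\},\qquad\text{where}\quad X_q=\{x\in X:\|qx/H\|\le1/M\}.
\]
It therefore suffices to prove that
\begin{equation}\label{lines}
\sum_{0\le q\le Q}\Bigl(\sum_{x\in X_q}y(x)\Bigr)^2\ll QL^CQ_0^{-\lambda/10}.
\end{equation}

The term $q=0$ is at most $|X|$. We split the others into ranges $q\sim Q_1$ with $Q_1\le Q$, and put $\delta=1/(MQ_1)\ge1/H$. To $x\in X_q$ attach the fraction $b/q$, where $b$ is the integer nearest to $qx/H$. It lies within $\delta$ of $x/H$. Write its reduced denominator as $q_0=2^vd$ with $d$ odd. Every $\alpha\in I_x$ satisfies $\|2^iq_0\alpha\|\le2/M$, and $2^iq_0\le N/M$. Since $\alpha\notin\M^*$, we must have $d>Q_0$. Integrating \eqref{grid} over shifts of size at most $2\delta$, we get
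\begin{equation}\label{count}
\#\{x\in X:\|x/H-b/q_0\|\le\delta\text{ for some }b\}\ll Lq_0d^{-\lambda/5}Q/Q_1.
\end{equation}

\smallskip\noindent\textbf{The fractions with $d\le M$.}
At the cost of a factor $L^C$ we fix $v$ and a range $d\sim D$, where $Q_0\ll D\le M$ and $2^vD\le2Q_1$. Let $F_d$ be the sum of $y(x)$ over those $x\in X$ for which $x/H$ is within $\delta$ of a reduced fraction with denominator $2^vd$. As $d$ varies, these fractions are $\gg2^{-v}D^{-2}\gg\delta$ apart. So each $x$ occurs for $O(1)$ values of $d$, and \eqref{count} gives
\[
\sum_dF_d^2\ll L2^vD^{1-\lambda/5}Q/Q_1.
\]
The contribution to \eqref{lines} is therefore at most
\[
\sum_{q\sim Q_1}\Bigl(\sum_{2^vd\mid q}F_d\Bigr)^2
\ll\frac{Q_1}{2^v}\sum_{d,d'}\frac{F_dF_{d'}}{[d,d']}
\ll\frac{Q_1D^{\epsilon-1}}{2^v}\sum_dF_d^2\ll LQQ_0^{-\lambda/10}.
\]

\smallskip\noindent\textbf{The fractions with $d>M$.}
Let $X_q'$ be the corresponding part of $X_q$. By duality it suffices to bound
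\begin{equation}\label{dual}
\sum_{q,q'\sim Q_1}c_qc_{q'}|X_q'\cap X_{q'}'|
\end{equation}
by $Q$ times a negative power of $N$, whenever $c_q\ge0$ and $\sum c_q^2=1$. By \eqref{count}, the $x$ to which $q$ and $q'$ attach the same fraction contribute
\[
\ll\frac{LQ}{Q_1M^{\lambda/5}}\sum_{q_0}q_0\Bigl(\sum_{q_0\mid q}c_q\Bigr)^2\ll QN^\epsilon M^{-\lambda/5}.
\]

The remaining $x$ are treated by dilating by primes. Let $\Gamma$ be the $\delta$-neighbourhood of $X/H$, and let $\Gamma^*$ be the union of the sets $\ell\Gamma$ over the primes $\ell\sim Y$. Then $\meas\Gamma^*\ll Y^2|X|\delta$. For given $q,q'$ put $\Delta(\theta)=q'b-qb'$, where $b,b'$ are the integers nearest to $q\theta$ and $q'\theta$. This function has period $1$ and size $O(Q)$. The number of remaining $x$ is at most $H\meas\mathcal A$, where
\[
\mathcal A=\{\theta\in\Gamma:\|q\theta\|\le3/M,\ \|q'\theta\|\le3/M,\ \Delta(\theta)\ne0\}.
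\]

Let $\ell\sim Y$ be one of the $\gg Y/L$ primes not dividing $q$. Multiplication by $\ell$ is injective on $\mathcal A$, because $\|qa/\ell\|\le6/M$ forces $\ell\mid a$. Hence $\meas(\ell\mathcal A)=\ell\meas\mathcal A$. Also $\Delta(\ell\theta)=\ell\Delta(\theta)\ne0$ on $\mathcal A$. A point $\beta\in\ell\mathcal A$ thus has $\ell\mid\Delta(\beta)\neq0$, which is possible for only $O(1)$ primes $\ell\sim Y$. It follows that
\[
\meas\mathcal A\ll LY^{-2}\meas\{\beta\in\Gamma^*:\|q\beta\|\le6Y/M,\ \|q'\beta\|\le6Y/M\}.
\]

Let $\Psi\ge0$ be a trigonometric polynomial of degree at most $M/Y$, with coefficients $O(Y/M)$, such that $\Psi(t)\ge1$ for $\|t\|\le6Y/M$. The function $\sum_qc_q\Psi(q\beta)$ has mean $O(Y\sqrt{Q_1}/M)$. By Parseval's identity and the divisor bound, its variance is $O(N^\epsilon Y/M)$. So the remaining part of \eqref{dual} is
\begin{align*}
\ll\frac{HL}{Y^2}\int_{\Gamma^*}\Bigl(\sum_qc_q\Psi(q\beta)\Bigr)^2d\beta
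&\ll\frac{HN^{2\epsilon}}{Y^2}\Bigl(\frac{Y^2|X|}{MQ_1}\cdot\frac{Y^2Q_1}{M^2}+\frac YM\Bigr)\\
&=N^{2\epsilon}\Bigl(Y^2|X|+\frac QY\Bigr).
\end{align*}
By \eqref{Xsize} this is $O(QN^{2\epsilon}/Y)$, which proves \eqref{lines}.
\end{proof}

On $\M^*$ we argue as Saffari and Vaughan \cite{SV} do for the Selberg integral. Two results on the zeros of $\prod_{\chi\bmod q}L(s,\chi)$ are needed. By Huxley \cite{Hux} and Jutila \cite{Jut}, the number of zeros with real part at least $x\in[1/2,1]$ and height at most $U\ge 1$ is
\begin{equation}\label{density}
\ll(qU)^{(12/5+\epsilon)(1-x)}.
\end{equation}
By Iwaniec \cite{Iwa}, together with the Vinogradov--Korobov region for $\zeta(s)$, every zero $\rho$ of height at most $U$ satisfies
\begin{equation}\label{free}
(1-\re\rho)^{-1}\ll\sum_{p\mid q}\log p+(\mathcal L\log2\mathcal L)^{3/4},\qquad\mathcal L=\log q(U+3).
\end{equation}
The only possible exception is a real zero belonging to a real character.

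\begin{lem}\label{selberg}
We have $\int_{\M^*\setminus\M}|\widehat\vartheta(\alpha)|^2d\alpha\ll NL^2/Q_0$.
\end{lem}

\begin{proof}
Let $\eta$ be a smooth cutoff supported on $[1/Q_0,1]$ and equal to $1$ on $[2/Q_0,1-1/Q_0]$, with $\eta^{(k)}\ll_kQ_0^k$. By Parseval's identity we may replace $\widehat\vartheta/\varpi$ by $S(\alpha)=\sum\Lambda(n)\eta(n/N)e(n\alpha)$.

Fix one of the $O(LQ_0)$ moduli $q=2^id$ in the definition of $\M^*$. Write $\alpha=a/q+\beta$ with $|\beta|\le2N^{-0.19}/q$. Let $I(\beta)=\int\eta(x/N)e(x\beta)dx$, and let
\[
S_\chi(\beta)=\sum_n\Lambda(n)\chi(n)\eta(n/N)e(n\beta)-1_{\chi=\chi_0}I(\beta).
\]
If $q_a$ is the reduced denominator of $a/q$, orthogonality gives
\[
\sum_{a\bmod q}\Bigl|S\Bigl(\frac aq+\beta\Bigr)-\frac{\mu(q_a)}{\varphi(q_a)}I(\beta)\Bigr|^2\ll L\sum_{\chi\bmod q}|S_\chi(\beta)|^2+qL^4.
\]
The subtracted term vanishes unless $q_a\mid2d$. In that case $|\beta|>Q_0^2/N$ outside $\M$, and $I(\beta)\ll1/|\beta|$. So these terms contribute $O(NL/Q_0^2)$ for each $q$.

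Put $U=N^{0.81+\epsilon}/q$. The explicit formula, with the contour moved to $\re s=-1/2$, gives
\[
S_\chi(\beta)=-\int\eta(x/N)\sum_{|\operatorname{Im}\rho|\le U}x^{\rho-1}e(x\beta)\,dx+O(N^{1/3}),
\]
the higher zeros being negligible by repeated integration by parts. By Plancherel's theorem, the integral of $\sum_\chi|S_\chi|^2$ over our range of $\beta$ is
\[
\ll NL^{O_B(1)}\sum_\chi\sum_{|\operatorname{Im}\rho|\le U}N^{2\re\rho-2}+N^{1/2}.
\]
A real character modulo $q$ has conductor at most $8Q_0$. So \eqref{free} and Siegel's theorem give $\re\rho\le1-L^{-4/5}$ for all these zeros. Since $0.81\cdot12/5<2$, estimate \eqref{density} shows that the last display is $O(N\exp(-L^{1/6}))$. Summing over $q$ proves the lemma.
\end{proof}

The last lemma concerns sieve weights. Let $\psi_1,\psi_2$ be fixed smooth real functions on $[0,\infty)$, supported on $[0,r_1]$ and $[0,r_2]$, where $\rho:=r_1+r_2<1$. Put
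\begin{gather*}
\Lambda_\psi(n)=\sum_{d\mid n}\mu(d)\psi\Bigl(\frac{\log d}{\log N}\Bigr),\qquad
[\psi_1,\psi_2]=\int_0^\infty\psi_1'\psi_2',\\
\nu=\varpi(\log N)\Lambda_{\psi_1}\Lambda_{\psi_2}\one,\qquad
\nu^\circ=\nu-[\psi_1,\psi_2]\one,\qquad U_u(n)=\nu^\circ(n)\nu^\circ(n+u).
\end{gather*}

\begin{lem}\label{sieve}
There is an absolute integer $k_0$ such that the following hold, where $u$ is a shift of order $2k_0$.
\begin{enumerate}
\item[(i)] $\av{\nu^\circ}=o(1)$ and $\|\T^{k_0}f\|_4\ll1$.
\item[(ii)] If $\rho<(1+0.9\lambda)/2$, then $\limsup\|\T^{k_0+k}\nu^\circ\|_2\ll\lambda^k$.
\item[(iii)] If $2\rho<(1+0.9\lambda)/2$, then $\limsup\E\|\T^{k_0+k}U_u\|_2\ll\lambda^k$.
\end{enumerate}
Here $\lambda\in(0,1)$ and $k\ge0$ are fixed, and the implied constants depend only on $\psi_1,\psi_2$.
\end{lem}

\begin{proof}
Write $e^x\psi_j(x)=\int\widetilde\psi_j(t)e^{-itx}dt$ for $x\ge0$, with $\widetilde\psi_j$ rapidly decreasing, and put $s_j=(1+it_j)/\log N$. Then $\nu=\one\nu^*$, where
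\begin{gather*}
\nu^*(n)=\varpi\log N\iint\widetilde\psi_1(t_1)\widetilde\psi_2(t_2)\,z(n)\,dt_1\,dt_2,\\
z(n)=\prod_{p\mid n,\ p\nmid W}(1-p^{-s_1})(1-p^{-s_2}).
\end{gather*}
By Mertens' estimates,
\begin{equation}\label{mertens}
\prod_{p\le N,\ p\nmid W}\Bigl(1+\frac{|z(p)|-1}p\Bigr)\ll\frac{(1+|t_1|+|t_2|)^C}{\varpi\log N}.
\end{equation}

\smallskip\noindent\textbf{Upper bounds.}
We apply Henriot's theorem \cite[Corollary 2]{Hen} to linear polynomials, in each reduced class modulo $W$. It gives the following. Let $l\le4$, let $h_1,\dots,h_l\in[-N,N]$ be distinct multiples of $W$, and let $z_1,\dots,z_l$ be multiplicative with $z_j(p^a)=z_j(p)\in[0,4]$. Then
\[
\Bigl\langle\prod_j(z_j\one)(\cdot+h_j)\Bigr\rangle\ll\prod_{i<j}\s(h_i-h_j)\prod_j\prod_{p\le N,\ p\nmid W}\Bigl(1+\frac{z_j(p)-1}p\Bigr).
\]
With \eqref{mertens} this yields $\av{\prod_j|\nu(\cdot+h_j)|}\ll\prod_{i<j}\s(h_i-h_j)$.

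If some of the $h_j$ coincide, then $\nu(n)\ll L\tau(n)^2$ gives the bound $O(L^{C_0})$ with $C_0$ absolute. Take $k_0>C_0$. Averaging with \eqref{sing} and \eqref{zero}, we obtain
\begin{equation}\label{bounded}
\|\T^{k_0}|\nu|\|_4\ll1,\qquad\E\|\T^{k_0}U_u\|_2^2\ll1.
\end{equation}
For the second bound the shifts are $0,u,v,u+v$, with $v$ an independent copy of $u$. If $\psi_1=\psi_2$ and $\psi_1(0)=1$, then $|f|\le\nu+\one$. This proves the second part of (i).

\smallskip\noindent\textbf{Coefficients.}
The functions $\nu^\circ$ and $U_u$ are divisor sums of levels $N^\rho$ and $N^{2\rho}$. Let $q$ be squarefree and prime to $W$, and let $(a,q)=1$. The mean value of $z(n)e(an/q)$ is an absolutely convergent product over $p\nmid W$. Its factor is $O(1/p)$ if $p\mid q$, and is $E_p=1+(z(p)-1)/p$ otherwise.

The product $\prod E_p$ is bounded by the right side of \eqref{mertens}. For bounded $t_1,t_2$ it equals $(1+o(1))\varpi^{-1}s_1s_2/(s_1+s_2)$. Hence the coefficients of $\nu$ are $O(C^{\omega(q)}/q)$, and its coefficient at $0$ tends to
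\[
\iint\frac{(1+it_1)(1+it_2)}{2+it_1+it_2}\widetilde\psi_1(t_1)\widetilde\psi_2(t_2)\,dt_1\,dt_2=[\psi_1,\psi_2].
\]
This is the standard computation of \cite[Lemma 4.1]{Pol}. As $\rho<1$, it proves the first part of (i).

Now let $u\ne0$, and let $z'$ and $E_p'$ correspond to a second pair of parameters. For the mean value of $z(n)z'(n+u)e(an/q)$, the factor at $p$ is $O(1/p)$ if $p\mid q$. It is $E_pE_p'(1+O(1/p))$ if $p\mid u$ and $p\nmid q$, and $E_pE_p'(1+O(p^{-2}))$ otherwise. So the coefficients of $U_u$ satisfy
\[
A(a/q)\ll\s(u)C^{\omega(q)}/q,\qquad A(0)\ll\s(u)-1+o(1).
\]

By Lemma~\ref{divsum}, \eqref{sing} and \eqref{zero}, we get $\sigma_{\nu^\circ}((\lambda,1])=o(1)$ in case (ii), and $\E\,\sigma_{U_u}((\lambda,1])=o(1)$ in case (iii). Both claims now follow from \eqref{bounded} and the inequality
\[
\|\T^{k_0+k}F\|_2^2\le\lambda^{2k}\|\T^{k_0}F\|_2^2+\sigma_F((\lambda,1]).\qedhere
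\]
\end{proof}

\section{The large values of $T$}

We prove \eqref{goal1}. Fix $\lambda\in(10/27,1)$, so that $2/3<(1+0.9\lambda)/2$.

By the Siegel--Walfisz theorem, $\widehat f$ differs on $\M$ by $O(NQ_0^{-4})$ from the transform of the divisor sum
\[
\one(n)\sideset{}{'}\sum_{1<q\le Q_0^2}\frac{\mu(q)}{\varphi(q)}\sum_{\substack{a\bmod q\\(a,q)=1}}e(an/q).
\]
This sum has $A(0)=0$. Hence $\M$ contributes $o(1)$ to \eqref{goal1}, by Lemma~\ref{divsum}. Outside $\M$, Lemma~\ref{typeI} disposes of $\one$, and Lemma~\ref{selberg} disposes of $\vartheta$ on $\M^*$. On $E(\lambda)\setminus(\M\cup\M^*)$ we may, by Parseval's identity, replace $\vartheta/\varpi$ by the restriction of $\Lambda$ to the odd $n\le N$.

Heath-Brown's identity \cite{HB} writes this function as a combination of $O(L^8)$ convolutions, cut off at $N$. Each has at most eight odd variables $n_j\sim N_j=N^{x_j}$, where the $N_j$ are powers of two. Any variable with $x_j>1/4$ has coefficient $1$ or $\log n_j$. By Parseval's identity we may assume that $0.99\le\sum x_j\le1$.

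If some $x_j>1/3$, we sum over $n_j$ first and apply Lemma~\ref{typeI} with $D\ll N^{2/3}$.

Otherwise some subsum of the $x_j$ lies in $[0.19,1/3]$. Indeed, suppose not. Then every $x_j<0.19$. Start with the largest $x_j$, and add one at a time the others which are at most $0.14$. No step can cross the interval, so the total stays below $0.19$. The remaining $x_j$ sum to more than $0.8$, so there are at least five of them. Thus at least six of the $x_j$ exceed $0.14$. The two smallest of these have their sum in $(0.28,1/3]$, a contradiction.

Grouping the variables, we get a bilinear sum with the ranges of Lemma~\ref{typeII} and with coefficients bounded by $(L\tau)^C$. Perron's formula removes the condition $mk\le N$ at the cost of a factor $O(L)$. The terms with $|a_m|>Q_0^{\lambda/40}$ have mean square $O(NL^CQ_0^{-\lambda/20})$ over the whole circle, by the usual bounds for moments of $\tau$. Lemma~\ref{typeII} gives the same bound for the other terms on $E(\lambda)\setminus\M^*$. Taking $B$ large proves \eqref{goal1}.

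\section{The intermediate values of $T$}\label{middle}

We prove \eqref{goal2}. Pass to a sequence of $N$ along which the left side tends to its upper limit. By Lemma~\ref{sieve}(i), the measures $t^{2k_0}d\sigma_f(t)$ are bounded, and we may assume that they converge weakly. We write the limit on $(0,1]$ as $t^{2k_0}d\sigma(t)$.

Choose continuous functions $e_1,\dots,e_J\ge0$ on $[0,1]$ with $\sum e_i\le1$, with equality on $[\delta,1]$. If their supports are short enough, we can choose numbers $\lambda_i\in(0,1)$ and $r_i$ such that
\[
\operatorname{supp}e_i\subset(\lambda_i,1],\qquad0<r_i<r(\lambda_i),\qquad r(t)\le(1+\epsilon)r_i\ \text{ on }\operatorname{supp}e_i.
\]
Take $r_0$ slightly less than $1/2$. For $0\le i\le J$ choose a smooth $\psi_i$ supported on $[0,r_i]$ with $\psi_i(0)=1$. Taking $\psi_i$ nearly linear, we can arrange that
\[
[\psi_0,\psi_0]\le2(1+\epsilon),\qquad[\psi_i,\psi_i]\le(1+\epsilon)/r_i\quad(i\ge1).
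\]
Let $\nu_{ij}$ and $\nu_{ij}^\circ$ be the weights formed from $\psi_i$ and $\psi_j$.

Let $\mathcal P$ be the space of real polynomials divisible by $t^{2k_0+1}$, with the norm $|\phi|_*=\sup_{(0,1]}|\phi(t)|t^{-2k_0-1}$. For $\phi\in\mathcal P$ put $F_\phi=\phi(\T)f$. Then $\|F_\phi\|_4\ll_\phi1$, and $\av{\one F_\phi}=o(1)$ by the prime number theorem. Since all shifts are $o(N)$, we also have
\[
\av{\vartheta F_\phi}\to\int\phi\,d\sigma,\qquad\av{\one F_\phi F_{\phi'}}\to\int\phi\phi'\,d\sigma\qquad(\phi,\phi'\in\mathcal P).
\]

\smallskip\noindent\textbf{A preliminary bound.}
Let $i\ge1$, and write $F_\phi=\T^{k_0+1}\Phi$, where $\|\Phi\|_2\ll|\phi|_*$ and $\|\Phi\|_4\ll_\phi1$. By Cauchy's inequality,
\[
\av{\nu_{ii}F_\phi^2}\le\av{(\T^{k_0+1}\nu_{ii})\Phi^2}\le[\psi_i,\psi_i]\|\Phi\|_2^2+\|\T^{k_0+1}\nu_{ii}^\circ\|_2\|\Phi\|_4^2.
\]
Since $2r_i<1/2$, Lemma~\ref{sieve}(ii) applies with every $\lambda>0$, and so the last term is $o(1)$. Hence $\limsup\av{\nu_{ii}F_\phi^2}\ll|\phi|_*^2$.

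Now $\nu_{ij}^2=\nu_{ii}\nu_{jj}$ and $\av{\nu_{00}}\ll1$. So, along a further subsequence, the limits
\[
C_i(\phi)=\lim\av{\nu_{0i}^\circ F_\phi},\qquad B_{ij}(\phi,\phi')=\lim\av{\nu_{ij}^\circ F_\phi F_{\phi'}}\qquad(i,j\ge1)
\]
exist on $\mathcal P$ and are bounded forms for the norm $|\cdot|_*$. By Weierstrass' theorem they extend to $t^{2k_0+1}C[0,1]$.

\smallskip\noindent\textbf{The sieve inequality.}
Let $\phi_1,\dots,\phi_J\in\mathcal P$. Every $\Lambda_{\psi_i}$ equals $1$ on the support of $\vartheta$. Therefore
\[
\vartheta\Bigl(\frac12+\sum_iF_{\phi_i}\Bigr)^2\le\varpi(\log N)\one\Bigl(\frac12\Lambda_{\psi_0}+\sum_iF_{\phi_i}\Lambda_{\psi_i}\Bigr)^2.
\]
We take averages, and use Cauchy's inequality and $\av\vartheta\to1$ on the left. In the limit we get
\begin{equation}\label{key}
\begin{split}
\Bigl(\frac12+\sum_i\int\phi_i\,d\sigma\Bigr)^2\le{}&\frac{1+\epsilon}2+\sum_{i,j}[\psi_i,\psi_j]\int\phi_i\phi_j\,d\sigma\\
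&+\sum_iC_i(\phi_i)+\sum_{i,j}B_{ij}(\phi_i,\phi_j).
\end{split}
\end{equation}
By continuity this holds for $\phi_i=r_ie_i$. We claim that the second line then vanishes.

We use the following fact. A finite signed measure on $[0,1]$ whose $k$-th moments are $O(\lambda^k)$ vanishes on $(\lambda,1]$. Indeed, its Cauchy transform extends holomorphically to $|z|>\lambda$, and the Stieltjes inversion formula applies.

\smallskip\noindent\textbf{Vanishing of $C_i$.}
We have $r_0+r_i<(1+0.9\lambda_i)/2$. So parts (i) and (ii) of Lemma~\ref{sieve} give
\[
|C_i(t^{2k_0+k})|\le\limsup\|\T^{k_0+k}\nu_{0i}^\circ\|_2\|\T^{k_0}f\|_2\ll\lambda_i^k\qquad(k\ge1).
\]
By the Riesz representation theorem and the fact above, $C_i(e_i)=0$.

\smallskip\noindent\textbf{Vanishing of $B_{ij}$.}
By symmetry we may assume that $r_i\ge r_j$. Then
\begin{equation}\label{level}
2(r_i+r_j)<(1+0.9\lambda_i^2)/2.
\end{equation}
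Fix $\phi'\in\mathcal P$. Write $F_{\phi'}=\T^{k_0}\Phi_2$ with $\|\Phi_2\|_2\ll_{\phi'}1$, and put $\Phi_1=\T^{k_0}f$. Let $h$ be a shift of order $k_0+k$, and let $h',h''$ have order $k_0$, all three being independent. The substitution $y=n+h+h'$ gives
\begin{align*}
Z:=\av{\nu_{ij}^\circ\cdot\T^{2k_0+k}f\cdot F_{\phi'}}
&=\E\av{\nu_{ij}^\circ(n)\Phi_1(n+h)\Phi_2(n+h')}\\
&=\E_h\av{\Phi_2(y-h)\,\E_{h'}\Phi_1(y-h')\nu_{ij}^\circ(y-h-h')}.
\end{align*}
We apply Cauchy's inequality in $(y,h)$. With $U_u$ formed from $\nu_{ij}^\circ$, we obtain
\begin{align*}
Z^2&\le\|\Phi_2\|_2^2\,\E_{h',h''}\av{\Phi_1(y-h')\Phi_1(y-h'')\,(\T^{k_0+k}U_{h'-h''})(y-h')}\\
&\le\|\Phi_2\|_2^2\,\|\Phi_1\|_4^2\,\E\|\T^{k_0+k}U_{h'-h''}\|_2.
\end{align*}
By \eqref{level}, Lemma~\ref{sieve}(iii) applies with $\lambda=\lambda_i^2$. Hence $B_{ij}(t^{2k_0+k},\phi')\ll_{\phi'}\lambda_i^k$ for all $k\ge1$. As before, $B_{ij}(e_i,\phi')=0$. By continuity $B_{ij}(e_i,e_j)=0$, which proves the claim.

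\smallskip\noindent\textbf{Conclusion.}
Put $m=\sum_ir_i\int e_i\,d\sigma$. We have $[\psi_i,\psi_j]\le(1+\epsilon)(r_ir_j)^{-1/2}$ and $(\sum\sqrt{r_i}\,e_i)^2\le\sum r_ie_i$. So \eqref{key} becomes
\[
(\tfrac12+m)^2\le(1+\epsilon)(\tfrac12+m),
\]
that is, $m\le\frac12+\epsilon$. The upper limit of the left side of \eqref{goal2} is at most $(1+\epsilon)m$. As $\epsilon$ is arbitrary, \eqref{goal2} follows.

\section{The local densities}

We prove \eqref{goal3}. Since $N$ is even, the prime $2$ contributes a factor $1$. So in this section we define $m_1,m_2$ with $W/2$ in place of $W$, and $\E$ is the mean over $n$ modulo $W/2$.

Let $z(a/q)$ be the mean of $e(2^ja/q)$ over a period in $j$. By Parseval's identity,
\[
\E m_k^2\le\sum_{q\text{ odd}}\frac{\mu^2(q)}{\varphi(q)^2}\sum_{\substack{a\bmod q\\(a,q)=1}}|z(a/q)|^{2k}=1+A(k).
\]
Here $A(k)$ are the constants of Khalfalah and Pintz, who proved \cite[Theorem 2]{KP} that $A(1)<0.27926$ and $A(2)<0.05549$. See also \cite[\S3.1]{JT}, and \cite[\S3]{LL} for this form of the series. Thus
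\begin{equation}\label{KP}
\E m_1^2\le1.28,\qquad\E m_2^2\le1.056.
\end{equation}

On the class $n\equiv c\pmod3$ write $m_1(n)=a_cx$ and $m_2(N-n)=b_cy$, where $x$ and $y$ have conditional mean $1$. Let $v_c$ and $v_c'$ be their conditional variances. We have $a_0=3/2$ and $a_1=a_2=3/4$. Also $b_c=3/4$ if $c\equiv N$, and $b_c=9/8$ otherwise.

Put $s=\min(\sqrt x,1.2375)$. For $x,y\ge0$ we have the elementary inequalities
\[
s\ge\frac{x(3.63-x)}{2.662},\qquad|s-1|\le|x-1|,\qquad\sqrt y\ge1+\frac{y-1}2-\frac{(y-1)^2}2.
\]
Hence the conditional mean of $\sqrt{xy}\ge s\sqrt y$ is at least
\[
\frac{2.63-v_c}{2.662}-\frac12\sqrt{v_cv_c'}-0.619\,v_c'\ge0.9879-0.476\,v_c-1.244\,v_c',
\]
where we used $\frac12\sqrt{v_cv_c'}\le\frac1{10}v_c+\frac58v_c'$. So the left side of \eqref{goal3} is at least
\begin{equation}\label{affinity}
\sum_c\kappa_c(0.9879-0.476\,v_c-1.244\,v_c'),\qquad\kappa_c=\tfrac13\sqrt{a_cb_c}.
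\end{equation}
Up to the order of the last two entries, $(\kappa_0,\kappa_1,\kappa_2)$ equals $(\sqrt2/4,\sqrt6/8,\sqrt6/8)$ if $3\mid N$, and $(\sqrt3/4,1/4,\sqrt6/8)$ otherwise. In both cases $\sum\kappa_c\ge0.9659$.

By \eqref{KP} we have $\frac13\sum b_c^2v_c'\le1.056-33/32$. Since $a_c^{1/2}b_c^{-3/2}\le4\sqrt2/3$, it follows that $\sum\kappa_cv_c'\le0.047$.

Let $S_0$ and $S_1$ be the means, over even and odd $j$ modulo $P$ respectively, of
\[
\prod_{p\mid W,\ p>3}\Bigl(1-\frac1{(p-1)^2}\Bigr)\prod_{p\mid(W,2^j-1),\ p>3}\frac{p-1}{p-2}.
\]
When $c\ne0$, only exponents of one parity contribute to $m_1(n)$. Expanding the square therefore gives
\[
1+v_0=\tfrac12(S_0+S_1),\qquad1+v_1=1+v_2=S_0.
\]
So \eqref{KP} says that $\frac34S_0+\frac38S_1\le1.28$. The first product above exceeds $0.8802$, and the primes $7$, $31$ and $23$ show that
\[
S_1\ge0.8802\Bigl(1+\frac1{15}+\frac1{145}+\frac1{231}\Bigr)>0.948.
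\]
Under these two constraints $\sum\kappa_cv_c$ is largest when both are equalities. Its value there is less than $0.175$ if $3\mid N$, and less than $0.169$ otherwise. Thus \eqref{affinity} is at least
\[
0.9879\cdot0.9659-0.476\cdot0.175-1.244\cdot0.047>0.812,
\]
which proves \eqref{goal3}.

\section{Proof of the Theorem}\label{final}

Define the $W$-periodic weight
\[
\eta(n)=\min\bigl(200,\ (m_1(n)m_2(N-n))^{-1/2}\bigr).
\]
For square-summable $F_1,F_2$ supported on $\U$, put
\[
\mathcal B(F_1,F_2)=\frac1{\varpi^2N}\sum_n\eta(n)\,(F_1*g)(n)\,(F_2*g*g)(N-n).
\]
Each representation of $N$ contributes $O(1/(N\log N))$ to $\mathcal B(\vartheta,\vartheta)$. So it suffices to prove that $\mathcal B(\vartheta,\vartheta)\gg1$.

Since $\min(200x^2,x)\ge x-1/800$, estimate \eqref{goal3} gives
\begin{equation}\label{main}
\mathcal B(\one,\one)\ge0.808+o(1).
\end{equation}
Each of $\mathcal B(f,\one)$ and $\mathcal B(\one,f)$ pairs $f$ with a bounded function which is $W$-periodic on $[1,N]$, apart from $O(2^L)$ points. Both are therefore $o(1)$, by the Siegel--Walfisz theorem.

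It remains to bound $\mathcal B(f,f)$. Since $T$ has period $1/W$, any bounded function of $\T$ preserves support in $\U$ and commutes with multiplication by $\eta$. It can thus be moved from one argument of $\mathcal B$ to the other. Write $f=f^\flat+f^\sharp$, where the transforms of the two parts are supported on $T<\delta$ and on $T\ge\delta$. Then
\[
\mathcal B(f,f)=\mathcal B(f^\flat,f^\flat)+\mathcal B(\T^{1/4}f^\sharp,\T^{-1/4}f^\sharp).
\]

Romanov's mean square estimate \cite{Rom} for the number of representations as $p+2^j$ gives $\sum_n(\vartheta*g)(n)^2\ll\varpi^2N$. The same holds for $\one*g$ by \eqref{KP}. As $|G|^2\le T$, we get
\begin{equation}\label{flat}
\mathcal B(f^\flat,f^\flat)\ll\sqrt\delta,
\end{equation}
with an absolute implied constant.

Next let $F$ be supported on $\U$. Then $(F*g_r)(n)$ vanishes unless $n-2^r\in\U$, and this holds for a proportion $\varpi m_1(n)$ of the $r\in[1,P]$. A similar remark applies to pairs $r,r'$. By Cauchy's inequality,
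\begin{align*}
|(F*g)(n)|^2&\le\frac{\varpi m_1(n)}P\sum_r|(F*g_r)(n)|^2,\\
|(F*g*g)(n)|^2&\le\frac{\varpi m_2(n)}{P^2}\sum_{r,r'}|(F*g_r*g_{r'})(n)|^2.
\end{align*}
The weight $\eta$ cancels the factors $m_1$ and $m_2$. So Cauchy's inequality and Parseval's identity give
\[
|\mathcal B(F_1,F_2)|^2\le\int t\,d\sigma_{F_1}(t)\int t^2\,d\sigma_{F_2}(t).
\]
In particular,
\[
|\mathcal B(\T^{1/4}f^\sharp,\T^{-1/4}f^\sharp)|\le\int_{[\delta,1]}t^{3/2}d\sigma_f(t).
\]
By \eqref{goal1}, the range $t>0.3704$ contributes $o(1)$. The function $t^{3/2}/r(t)$ is increasing on $(0,1]$ and is less than $1.606$ at $t=0.3704$. By \eqref{goal2}, the integral is therefore at most $0.803+o(1)$.

Together with \eqref{main} and \eqref{flat}, this gives
\[
\mathcal B(\vartheta,\vartheta)\ge0.808-0.803-O(\sqrt\delta)-o(1).
\]
Taking $\delta$ to be a sufficiently small constant proves the Theorem.

\end{document}
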